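\documentclass[twoside]{article}

\usepackage[margin=2cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\proten}{\mathbin{\widehat{\otimes}}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ip}[2]{{\langle {#1} , {#2} \rangle}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\D}{\mathbb D}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\begin{document}

\large
\title{The union problem for sets of spectral synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every non-discrete locally compact group, and in particular the circle,
contains two compact sets of spectral synthesis whose union is not of synthesis.
Neither set is a Ditkin set, so both the union problem and the $C$-set--$S$-set problem
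have negative answers.  The proof represents the multipliers of an ideal on a direct
sum, and rests on a universality result: every separable Banach space is isomorphic to
a complemented subspace of $A(E)$, for some set of synthesis $E$.  It also follows that
a product of two sets of synthesis need not be of synthesis.  Treating the multiplier
algebra of $A(G)$ in a similar way, we find, for $G=SL_4(\mathbb R)$, a function
$u\in A(G)$ which is not in the closure of $uA(G)$.
\end{abstract}

\section{Introduction}

Let $G$ be a locally compact group, and let $A(G)$ be its Fourier algebra, as defined in
\cite{eymard}.  When $G$ is abelian, this consists of the Fourier transforms of integrable
functions on the dual group $\hat G$.  A closed set $E\subseteq G$ determines two closed
ideals.  The larger, $I(E)$, consists of the functions which vanish on $E$; the smaller,
$J(E)$, is the closure of the functions with compact support disjoint from $E$.  We call
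$E$ a \emph{set of synthesis} (or $S$-set) if $I(E)=J(E)$, and a \emph{Ditkin set} (or
$C$-set, after Calder\'on) if each $f\in I(E)$ lies in the closure of $fJ(E)$.  Schwartz
showed in \cite{schwartz} that the sphere in $\mathbb R^3$ is not of synthesis, and
Malliavin showed in \cite{malliavin} that synthesis fails in every non-discrete abelian
group.

Ditkin sets are of synthesis, and are stable under finite unions.  This leads to two
old problems, see \cite[Section~7.5]{rudin}, \cite[Chapter~5]{kaniuth} and
\cite[Chapter~6]{KLbook}.  The \emph{union problem} asks if the union of two sets of
synthesis is of synthesis.  The \emph{$C$-set--$S$-set problem} asks if every set of
synthesis is a Ditkin set.  For sets of synthesis $E$ and $F$, the union is known to be of
synthesis if $E\cap F$ is a Ditkin set, see \cite[Section~5.2]{kaniuth}.  It is always
true that $f^2\in J(E\cup F)$ for $f\in I(E\cup F)$, which is the origin of the theory of
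weak synthesis, \cite{warner,KU}.  Atzmon showed in \cite{atzmon} that unions can fail to
be of synthesis in the Mirkil algebra, which is a regular Banach algebra but not a group
algebra.  As far as we are aware, neither problem has been decided for any non-discrete
abelian group.

We shall show that both problems have a negative answer in every non-discrete locally
compact group (Theorem~\ref{thm:main}).  We also answer a related question which goes back
to Eymard, see \cite{eymard,KL}: is $u$ in the closure of $uA(G)$, for every group $G$ and
every $u\in A(G)$?  This is so when $G$ has the approximation property of \cite{HK}.
We show that it is false for $SL_n(\mathbb R)$ when $n\geq4$ (Theorem~\ref{thm:eymard}).

Our use of direct sums resembles the way multipliers are treated by Daws in \cite{daws}, following
Young, \cite{young}.  The multiplier algebra is made to act co-ordinate wise on a direct sum
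of modules, and its predual is then reached through coefficients of this action.
In \cite{daws} the summands are non-commutative $L^p$ spaces with $p\rightarrow1$, so that
the sum is reflexive.  We have no need of reflexivity, and work at the end-point $p=1$.
This has a different advantage: an $\ell^1$ sum of copies of an ideal is again an ideal,
in the Fourier algebra of a larger group.  A sum of coefficients thereby becomes one function
paired with one functional, which is the sort of object that spectral synthesis is
concerned with.  We explain this in Section~\ref{sec:mult}.

To exploit this, we need sets of synthesis which encode prescribed linear relations.
These are built in Section~\ref{sec:cantor}, where we show that every separable Banach space
is complemented in $A(E)$, for some set of synthesis $E$ in the Cantor group.  Several
older ideas enter here.  We isolate the linear term of a Riesz product, as Drury did in
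\cite{drury}; the resulting projection is in the spirit of the lifting theorem of Godefroy
and Kalton, \cite{GK}; and the proof of synthesis is a variation on Herz's argument in
\cite{herz_cantor}.  In Section~\ref{sec:union} we combine this with Szankowski's subspace
of $\ell^1$ without the approximation property, \cite{szankowski}, and obtain the
counter-example in the Cantor group.  The relevance of the approximation property to
tensor products of algebras is well known, see \cite{tomiyama} and \cite{kraus}.
In Section~\ref{sec:transfer} we pass to other groups by the method of Varopoulos,
\cite{varopoulos}, and also treat Cartesian products.  Section~\ref{sec:infinity} deals
with Eymard's question.

For abelian harmonic analysis we refer to \cite{rudin} and \cite{GM}, and for Banach spaces
to \cite{LT}.  We write $\proten$ for the projective tensor product of Banach spaces, and
$\otimes$ for the algebraic one.  The Cantor group is $\D=\{\pm1\}^{\mathbb N}$.  For a
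closed set $E$, the \emph{restriction algebra} is $A(E)=A(G)/I(E)$, and the quotient map is
written $f\mapsto f|_E$.  For a measure $\mu$, we set $\mu(f)=\int f\,d\mu$.

\section{Multipliers of ideals}\label{sec:mult}

The definitions above make sense in any regular, semisimple, commutative Banach algebra
in which the elements of compact support are dense.  Recall that the \emph{hull} of an ideal
is the set of common zeros of its members.  A closed ideal has hull $E$ exactly when it lies
between $J(E)$ and $I(E)$, see \cite[Section~5.1]{kaniuth}.  Thus $E$ is of synthesis if and
only if there is just one closed ideal with hull $E$.  The following facts are standard.

\begin{lemma}\label{lem:standard}
Let $R\subseteq G$ be a set of synthesis.
\begin{enumerate}
\item If $E$ is a Ditkin set, then $E\cup R$ is of synthesis.
\item A closed set $E\subseteq R$ is of synthesis for $A(G)$ if and only if it is of
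synthesis for $A(R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $f\in I(E\cup R)$, then $f\in J(R)$, and so
$f\in\overline{fJ(E)}\subseteq J(E\cup R)$.  For (2), each closed ideal of $A(G)$ with hull
$E$ contains $J(E)\supseteq J(R)=I(R)$.  These ideals hence correspond bijectively to the
closed ideals of $A(R)$ with hull $E$.
\end{proof}

Now let $E\subseteq\D$ be closed.  Each $f\in A(\D\times\D)$ has a unique expansion
\[ f=\sum_{\gamma\in\hat\D}\gamma\otimes f_\gamma, \qquad f_\gamma\in A(\D), \qquad
\|f\|=\sum_\gamma\|f_\gamma\|, \]
and $f$ vanishes on $\D\times E$ if and only if each $f_\gamma$ lies in $I(E)$.  Clearly
also $A(\D)\otimes J(E)\subseteq J(\D\times E)$.  This proves the following.

\begin{lemma}\label{lem:sum}
We have isometric identifications
\[ I(\D\times E)=\ell^1-\bigoplus_{\gamma\in\hat\D}I(E)=A(\D)\proten I(E). \]
If $E$ is of synthesis, then so are $\D\times E$ and $E\times\D$.
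\end{lemma}

A multiplier $m$ of $I(E)$, or indeed any bounded operator on $I(E)$, thus acts
co-ordinate wise on $I(\D\times E)$, as $\id\otimes m$.  This resembles the
representation in \cite{daws}.  Its coefficients $m\mapsto\ip{\Psi}{(\id\otimes m)f}$
are exactly the functionals
\begin{equation}\label{eq:coeff}
m\mapsto\sum_i\ip{\psi_i}{mg_i} \qquad
\Big(g_i\in I(E),\ \psi_i\in I(E)^*,\ \sum_i\|\psi_i\|\|g_i\|<\infty\Big).
\end{equation}
To violate Ditkin's condition, we want such a functional which vanishes on $J(E)$, but not
on the identity.  By Grothendieck's criterion, \cite[Theorem~1.e.4]{LT}, a Banach space $X$
fails the \emph{approximation property} if and only if there are $y_i\in X$ and
$\phi_i\in X^*$ with
\begin{equation}\label{eq:ap}
\sum_i\|\phi_i\|\|y_i\|<\infty, \qquad \sum_i\ip{\phi_i}{y_i}=1, \qquad
\sum_i\ip{\phi_i}{y}y_i=0 \quad (y\in X).
\end{equation}
Such tensors will supply the cancellation which we need.  We use the following result
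from \cite{szankowski}.

\begin{theorem}[Szankowski]\label{thm:sz}
There is a closed subspace of $\ell^1$ which fails the approximation property.
\end{theorem}

Two tasks remain.  We must move a tensor satisfying (\ref{eq:ap}) from a subspace of
$\ell^1$ to an ideal $I(E)$.  We must then realise (\ref{eq:coeff}) by a pair $(f,\Psi)$
which behaves well under multiplication in the first variable.  The construction of the
next section does both.

\section{Restriction algebras of the Cantor group}\label{sec:cantor}

This section is devoted to the following result.

\begin{theorem}\label{thm:universal}
Let $Z$ be a separable Banach space.  There are a set of synthesis $E\subseteq\D$ and
linear maps $j:Z\rightarrow A(E)$ and $q:A(E)\rightarrow Z$ with $\|j\|\leq1$,
$\|q\|\leq2$ and $qj=\id_Z$.
\end{theorem}

\subsection{Spheres in finite cubes}

For a positive multiple $N$ of $4$, consider the group
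\[ \Omega_N=\{\omega\in\{\pm1\}^N : \omega_1\omega_2\cdots\omega_N=1\}
\cong\{\pm1\}^{N-1}. \]
Each character has the form $\gamma(\omega)=\prod_{i\in S}\omega_i$, where $S$ is determined
up to taking complements.  The \emph{degree} of $\gamma$ is $d(\gamma)=\min(|S|,N-|S|)$.
Define
\[ x(\omega)=\frac1N\sum_{i=1}^N\omega_i \qquad (\omega\in\Omega_N), \]
so that $\|x\|\leq1$ in $A(\Omega_N)$.  Call $t\in[-1/2,1/2]$ \emph{admissible} if
$N(1-t)/4$ is an integer.  A sequence of signs with mean $t$ then has an even number of
negative entries, and so lies in $\Omega_N$.  Let $\sigma_t$ be the uniform probability
measure on the sphere $\{x=t\}$.  We show that $\sigma_t$ is close, as a pseudomeasure,
to a Riesz product.

\begin{lemma}\label{lem:sphere}
Let $T\subseteq[-1/2,1/2]$ be a finite set of rationals with $0\in T$.  There is $N$ such
that each $t\in T$ is admissible, and for $t\in T$ and each character $\gamma$ of $\Omega_N$:
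\begin{enumerate}
\item if $d(\gamma)=1$, then $\sigma_t(\gamma)=t$;
\item if $d(\gamma)\geq2$, then $|\sigma_t(\gamma)|\leq1/2$ and
$|\sigma_t(\gamma)-\sigma_0(\gamma)|\leq2t^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We let $N\rightarrow\infty$ through the multiples of an integer chosen to make each
$t\in T$ admissible.  As $\sigma_t$ is invariant under permutations of the co-ordinates,
(1) always holds.  We claim that
\begin{equation}\label{eq:riesz}
\lim_N\ \max_{\gamma\neq1}\big|\sigma_t(\gamma)-t^{d(\gamma)}\big|=0 \qquad (t\in T).
\end{equation}
Fix $r\in\mathbb N$.  Under $\sigma_t$, the signs $\omega_1,\ldots,\omega_{2r}$ are a sample
without replacement from $N$ signs of mean $t$.  Their joint law hence converges to that
of $2r$ independent signs of mean $t$.  This deals with the characters of degree at most $r$.

If $r<d=d(\gamma)\leq N/2$, then after a permutation we may suppose that
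$\gamma(\omega)=\omega_1\omega_3\cdots\omega_{2d-1}$.  Let $B$ be the set where
$\omega_{2i-1}=\omega_{2i}$ for all $i\leq r$.  On the complement of $B$, exchanging the
entries of the first unequal pair is an involution which preserves $\sigma_t$ and changes
the sign of $\gamma$.  Thus
\[ |\sigma_t(\gamma)|\leq\sigma_t(B), \qquad
\lim_N\sigma_t(B)=\Big(\frac{1+t^2}{2}\Big)^r\leq(5/8)^r. \]
So the upper limit in (\ref{eq:riesz}) is at most $(5/8)^r+2^{-r}$, for every $r$, and the
claim follows.

Choose $0<\eta\leq1/4$ with $2\eta\leq t^2$ for all non-zero $t\in T$, and choose $N$ so
that each maximum in (\ref{eq:riesz}) is at most $\eta$.  If $d(\gamma)\geq2$, then
$|\sigma_t(\gamma)|\leq t^2+\eta$ for all $t\in T$, including $t=0$.  This gives (2).
\end{proof}

\subsection{Embedding a Banach space}

Replacing $Z$ by $Z\oplus_1\ell^1$, we may suppose that $Z$ is infinite-dimensional.
The characters of $\D$ are real, so $A(\D)$, $I(E)$ and $J(E)$ are closed under taking real
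and imaginary parts.  Until the final proof of this section, all functions will be
real-valued, and we regard $Z$ as a real Banach space.

By Markushevich's theorem, \cite[Section~1.f]{LT}, there is a biorthogonal system
$(z_k,z_k^*)_{k\geq1}$ such that $Z_0=\lin\{z_k\}$ is dense in $Z$, and the $z_k^*$
separate the points of $Z$.  Choose rationals $\epsilon_k>0$ with
\begin{equation}\label{eq:eps}
\epsilon_k\|z_k^*\|\leq\frac12, \qquad
\sum_{k\geq1}\epsilon_k\|z_k^*\|^2\|z_k\|\leq\frac12.
\end{equation}
Set $\zeta_0=0$ and $\zeta_k=\epsilon_kz_k^*$ for $k\geq1$.  Let $(w_n)$ enumerate those
rational linear combinations of the $z_k$ which have norm at most $1$.  For fixed $n$, we
have $\zeta_k(w_n)=0$ for all large $k$.  So
\[ T_n=\{\zeta_k(w_n):k\geq0\} \]
is a set to which Lemma~\ref{lem:sphere} applies.  Let $K_n$ be the resulting finite group,
with function $x_n$ and measures $\sigma_{n,t}$.  Put $K=\prod_nK_n$, which is isomorphic to
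$\D$, and regard $x_n$ as a function on $K$.  For $k\geq0$, define
\[ E_k=\{\omega\in K : x_n(\omega)=\zeta_k(w_n)\ (n\in\mathbb N)\}, \qquad
\mu_k=\bigotimes_n\sigma_{n,\zeta_k(w_n)}. \]
Thus $E_k$ is a product of spheres, and $\mu_k$ is a probability measure on $E_k$.  We shall
repeatedly use the following observation.
\begin{itemize}
\item[$(*)$] For each $m$ there is $k(m)$ such that, if $k>k(m)$, then the first $m$ factors
of $E_k$ and of $\mu_k$ agree with those of $E_0$ and of $\mu_0$.
\end{itemize}
In particular, $E=\bigcup_{k\geq0}E_k$ is closed.

Let $\mc P$ be the linear span of the characters of $K$, that is, the algebra of functions
depending on finitely many co-ordinates.  These are locally constant, so a member of $\mc P$
which vanishes on $E$ lies in $J(E)$.  Let $\mc B=A(K)/J(E)$, with quotient map $\pi$.
Members of $\mc B$ can be evaluated at points of $E$, and we have just seen that a member
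of $\pi(\mc P)$ which vanishes on $E$ is zero.

\begin{lemma}\label{lem:j}
There is a linear contraction $j_0:Z\rightarrow\mc B$ with $j_0(w_n)=\pi(x_n)$ for all $n$.
It maps $Z_0$ into $\pi(\mc P)$, and $j_0(z)$ takes the value $\zeta_k(z)$ on $E_k$, for
$z\in Z$ and $k\geq0$.
\end{lemma}
\begin{proof}
A finite sum $\sum c_nx_n$ takes the value $\zeta_k(\sum c_nw_n)$ on $E_k$.  If
$\sum c_nw_n=0$, then $\sum c_nx_n$ is hence a member of $\mc P$ which vanishes on $E$.
So $j_0$ is well-defined on $Z_0$.  We have $\|j_0(w_n)\|\leq1$, and for each $m$ the $w_n$
include a dense subset of the unit ball of the finite-dimensional space
$\lin\{z_1,\ldots,z_m\}$.  Thus $j_0$ is contractive on $Z_0$, and we extend by continuity.
\end{proof}

\begin{lemma}\label{lem:q}
There is a linear map $q_0:A(K)\rightarrow Z$ with $\|q_0\|\leq2$ and
\begin{equation}\label{eq:q}
\zeta_k(q_0f)=\mu_k(f)-\mu_0(f) \qquad (f\in A(K),\ k\geq0).
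\end{equation}
It vanishes on $I(E)$ and on the constants, and $q_0(x_n)=w_n$ for all $n$.
\end{lemma}
\begin{proof}
Define
\[ q_0f=\sum_{k\geq1}\epsilon_k^{-1}\big(\mu_k(f)-\mu_0(f)\big)z_k \qquad (f\in\mc P). \]
By $(*)$ the sum is finite, and (\ref{eq:q}) holds on $\mc P$.  It suffices to show that
$\|q_0\gamma\|\leq2$ for each character $\gamma$.  Indeed, $q_0$ then extends to
$A(K)=\ell^1(\hat K)$, and the remaining claims follow from (\ref{eq:q}), as the $\zeta_k$
separate points.

Write $\gamma$ as a finite product of non-trivial characters $\gamma_n$ of distinct factors
$K_n$.  Let $L_1$ be the set of $n$ with $d(\gamma_n)=1$, and $L_2$ the set of $n$ with
$d(\gamma_n)\geq2$.  By Lemma~\ref{lem:sphere}(1),
\[ \mu_k(\gamma)=c_k\prod_{n\in L_1}\zeta_k(w_n), \qquad\text{where}\qquad
c_k=\prod_{n\in L_2}\sigma_{n,\zeta_k(w_n)}(\gamma_n). \]
Notice that $|c_k|\leq1$ and $|\zeta_k(w_n)|\leq\|\zeta_k\|\leq1/2$.  Let $l=|L_2|$.
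Changing one factor at a time, and using Lemma~\ref{lem:sphere}(2), we get
\[ |c_k-c_0|\leq l\,2^{1-l}\cdot2\|\zeta_k\|^2\leq2\|\zeta_k\|^2. \]
Set $v=c_0w_n$ if $L_1$ is a singleton $\{n\}$, and $v=0$ otherwise.  Then
\[ \mu_k(\gamma)-\mu_0(\gamma)-\zeta_k(v)=\begin{cases}
c_k-c_0 &: L_1=\emptyset, \\
(c_k-c_0)\zeta_k(w_n) &: L_1=\{n\}, \\
c_k\prod_{n\in L_1}\zeta_k(w_n) &: |L_1|\geq2, \end{cases} \]
and in each case this has modulus at most $2\|\zeta_k\|^2$.  As $v\in Z_0$, we have
$v=\sum_{k\geq1}\epsilon_k^{-1}\zeta_k(v)z_k$.  So, by (\ref{eq:eps}),
\[ \|q_0\gamma-v\|\leq2\sum_{k\geq1}\epsilon_k^{-1}\|\zeta_k\|^2\|z_k\|\leq1. \]
Since $\|v\|\leq1$, we conclude that $\|q_0\gamma\|\leq2$.
\end{proof}

\begin{proposition}\label{prop:synthesis}
The set $E$ is of synthesis.
\end{proposition}
\begin{proof}
Define a bounded linear map
\[ \Phi:A(K)\rightarrow\mc B; \quad \Phi(f)=\mu_0(f)1+j_0(q_0f). \]
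Then $\Phi(1)=1$, and by (\ref{eq:q}), $\Phi(f)$ takes the value $\mu_k(f)$ on $E_k$.
For $m\in\mathbb N$ and $s\in K_1\times\cdots\times K_m$, let $e_s\in\mc P$ be the
indicator function of the cylinder determined by $s$.  For $f\in A(K)$, define
$f_s\in A(K)$ by $f_s(\omega)=f(s,\omega_{m+1},\omega_{m+2},\ldots)$, where now $\omega_n$
denotes the component of $\omega$ in $K_n$.  Set
\[ R_m:A(K)\rightarrow\mc B; \quad R_m(f)=\sum_s\pi(e_s)\Phi(f_s). \]
Write a character as $\gamma=\gamma'\gamma''$, where $\gamma'$ involves only the first $m$
factors, and $\gamma''$ only the others.  Then $R_m(\gamma)=\pi(\gamma')\Phi(\gamma'')$.
It follows that $\|R_m\|\leq\|\Phi\|$, and that $R_m(\gamma)=\pi(\gamma)$ for large $m$.
Hence $R_m(f)\rightarrow\pi(f)$ for each $f\in A(K)$.

Let $f\in I(E)$, and fix $m$ and $s$.  We shall show that $b=\pi(e_s)\Phi(f_s)$ is zero,
from which it follows that $\pi(f)=0$, as required.  Let $S$ be the set of $k\geq0$ such that
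$E_k$ meets the cylinder determined by $s$.  If $k\in S$ then, as $E_k$ is a product set,
$f_s$ vanishes on $E_k$, and so $\mu_k(f_s)=0$.  Thus $b$ vanishes on $E$, and it remains
to check that $b\in\pi(\mc P)$.

Suppose that $0\in S$.  By $(*)$, each $k>k(m)$ lies in $S$, so $\zeta_k(q_0f_s)=0$ for such
$k$.  As the $z_k^*$ separate points, $q_0f_s=\sum_{k\leq k(m)}z_k^*(q_0f_s)z_k$, which lies
in $Z_0$.  So $b\in\pi(\mc P)$ by Lemma~\ref{lem:j}.

Suppose that $0\notin S$.  By $(*)$, no $k>k(m)$ lies in $S$.  For such $k$, the element
$j_0(z_k)$ vanishes on $E\setminus E_k$.  So $\pi(e_s)j_0(z_k)$ is a member of $\pi(\mc P)$
which vanishes on $E$, and is hence zero.  By continuity, $\pi(e_s)j_0(Z)$ is contained in the
finite-dimensional space spanned by $\pi(e_s)j_0(z_k)$ for $k\leq k(m)$.  Again
$b\in\pi(\mc P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
By the proposition, $\mc B$ is the space of real-valued members of $A(E)$.  The map $q_0$
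induces $q:\mc B\rightarrow Z$ with $qj_0(w_n)=w_n$ for all $n$, so $qj_0=\id_Z$.  We now
return to complex scalars.  Extend $q_0$ and $q$ complex-linearly; the estimate on
characters still gives $\|q\|\leq2$.  Set
\[ j(z)=\tfrac12\big(j_0(z)-ij_0(iz)\big) \qquad (z\in Z). \]
Then $j$ is a complex-linear contraction, and $qj(z)=\frac12(z-i\cdot iz)=z$.
\end{proof}

\section{Unions of sets of synthesis}\label{sec:union}

We now carry out the two tasks set at the end of Section~\ref{sec:mult}.

\begin{proposition}\label{prop:ideal}
There is a set of synthesis $E\subseteq\D$ such that $I(E)$ fails the approximation property.
\end{proposition}
\begin{proof}
Let $X\subseteq\ell^1$ be given by Theorem~\ref{thm:sz}, with $(y_i)$ and $(\phi_i)$ as in
(\ref{eq:ap}).  Let $\rho:\ell^1\rightarrow Z=\ell^1/X$ be the quotient map, and let $E$, $j$
and $q$ be given by Theorem~\ref{thm:universal}.  Both $\ell^1$ and $A(\D)=\ell^1(\hat\D)$
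have the lifting property, so there are bounded linear maps
$\alpha:\ell^1\rightarrow A(\D)$ and $\beta:A(\D)\rightarrow\ell^1$ with
\[ \alpha(y)|_E=j\rho(y), \qquad \rho\beta(g)=q(g|_E) \qquad (y\in\ell^1,\ g\in A(\D)). \]
Then $\alpha(X)\subseteq I(E)$ and $\beta(I(E))\subseteq X$.  Furthermore,
$h=\beta\alpha-\id$ maps all of $\ell^1$ into $X$.

Let $g_i=\alpha(y_i)\in I(E)$ and $\psi_i=\phi_i\circ\beta|_{I(E)}\in I(E)^*$.  Then
$\sum_i\|\psi_i\|\|g_i\|<\infty$, and
\[ \sum_i\ip{\psi_i}{g}g_i=\alpha\Big(\sum_i\ip{\phi_i}{\beta g}y_i\Big)=0
\qquad (g\in I(E)). \]
With $(e_n)$ the unit vector basis of $\ell^1$, absolute convergence gives
\[ \sum_i\ip{\psi_i}{g_i}=1+\sum_i\ip{\phi_i}{hy_i}
=1+\sum_n\sum_i\ip{\phi_i}{he_n}y_i(n). \]
As $he_n\in X$, the inner sum is the $n$th co-ordinate of $\sum_i\ip{\phi_i}{he_n}y_i=0$.
So $(g_i)$ and $(\psi_i)$ satisfy (\ref{eq:ap}).
\end{proof}

\begin{proposition}\label{prop:coeff}
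Let $E\subseteq\D$ be closed, and let $(g_i)$ and $(\psi_i)$ be as in (\ref{eq:coeff}).
There are a set of synthesis $F\subseteq\D$, a function $f\in I(\D\times E)$ and a functional
$\Psi\in I(\D\times E)^*$ such that:
\begin{enumerate}
\item $\ip{\Psi}{(\id\otimes m)f}=\sum_i\ip{\psi_i}{mg_i}$ for each bounded operator
$m$ on $I(E)$;
\item $\Psi$ vanishes on $I(F)\otimes I(E)$;
\item if $\sum_i\ip{\psi_i}{g}g_i=0$ for all $g\in I(E)$, then $f$ vanishes on $F\times\D$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Z$ be the closed linear span of the $\psi_i$ in $I(E)^*$, and let $F$, $j$ and $q$ be
given by Theorem~\ref{thm:universal}.  Choose $a_i\in A(\D)$ with $a_i|_F=j(\psi_i)$ and
$\|a_i\|\leq2\|\psi_i\|$.  Using Lemma~\ref{lem:sum}, define
\[ f=\sum_ia_i\otimes g_i, \qquad \ip{\Psi}{a\otimes g}=\ip{q(a|_F)}{g}
\qquad (a\in A(\D),\ g\in I(E)). \]
Then (1) holds as $q(a_i|_F)=\psi_i$, and (2) is clear.  Under the hypothesis of (3),
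evaluating at $t\in\D$ shows that $\sum_ig_i(t)\psi_i=0$ in $Z$.  Hence
\[ f(\cdot,t)|_F=j\Big(\sum_ig_i(t)\psi_i\Big)=0 \qquad (t\in\D), \]
as claimed.
\end{proof}

\begin{theorem}\label{thm:cantor}
There are closed sets $E,F\subseteq\D$ such that $F\times\D$ and $\D\times E$ are of
synthesis in $\D\times\D$, while their union is not.
\end{theorem}
\begin{proof}
Take $E$, $(g_i)$ and $(\psi_i)$ from Proposition~\ref{prop:ideal}, and then $F$, $f$ and
$\Psi$ from Proposition~\ref{prop:coeff}.  By Lemma~\ref{lem:sum}, both $F\times\D$ and
$\D\times E$ are of synthesis.  Let $U$ be their union, so that $f\in I(U)$.  The closure of
$I(F)\otimes I(E)$ is a closed ideal of $A(\D\times\D)$ with hull $U$, and so contains $J(U)$.
It lies in $I(\D\times E)$ and is annihilated by $\Psi$.  However, taking $m=\id$ gives
$\ip{\Psi}{f}=1$.  Thus $f\notin J(U)$.
\end{proof}

\section{Passing to other groups}\label{sec:transfer}

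\subsection{Tensor algebras}

The results of this subsection are due to Varopoulos, \cite{varopoulos}; see also
\cite[Chapter~11]{GM}.  They are most often used to transfer the failure of synthesis.
As we must transfer synthesis as well, we include the relevant arguments.

Let $L$ be a non-discrete locally compact abelian group, written additively.  By
\cite[Theorems~2.5.5 and~5.2.2]{rudin}, $L$ contains a Cantor set $P$ which is a Kronecker
set or a set of type $K_p$.  That is, the restrictions to $P$ of the characters of $L$ form a
uniformly dense subset of $C(P,\Lambda)$, where $\Lambda$ is either $\mathbb T$ or the group
of $p$th roots of unity, for some $p\geq2$.  Split $P$ into disjoint Cantor sets $P_1$ and
$P_2$, and set
\[ R=P_1+P_2, \qquad V=C(P_1)\proten C(P_2). \]
The basic theorem of Varopoulos states that addition is a homeomorphism
$P_1\times P_2\rightarrow R$, which identifies $A(R)$ with $V$, up to equivalence of norms.

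\begin{lemma}\label{lem:R}
The set $R$ is of synthesis for $A(L)$.
\end{lemma}
\begin{proof}
A functional $S\in A(L)^*$ with compact support can be applied to characters, and
$\|S\|=\sup_\chi|S(\chi)|$.  Let $\epsilon>0$.  As points of $\mathbb T$ are of synthesis,
there are $\delta>0$ and $h\in A(\mathbb T)$ with $\|h\|\leq\epsilon$ and $h(z)=z-1$ for
$|z-1|<\delta$.  If $c\in\mathbb T$ and $|\chi-c|<\delta$ on the support of $S$, then
$\chi-c=c\,h(\overline c\chi)$ near this support, and so
\begin{equation}\label{eq:near}
|S(\chi)-cS(1)|\leq\epsilon\|S\|.
\end{equation}

Now let $S$ annihilate $J(R)$.  Applying (\ref{eq:near}) to $\chi'S$ and
$\chi\overline{\chi'}$, we see that $|S(\chi)-S(\chi')|\leq\epsilon\|S\|$ whenever
$|\chi-\chi'|<\delta/2$ on $P$.  So $\chi\mapsto S(\chi)$ induces a continuous function
$\tilde S$ on $C(P,\Lambda)$, bounded by $\|S\|$.  Partition $P_1$ and $P_2$ into finitely
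many non-empty clopen sets $B_a$ and $C_b$ respectively.  The compact sets $B_a+C_b$ are
disjoint, so $S=\sum S_{a,b}$ with $S_{a,b}$ supported in $B_a+C_b$.  Suppose that
$g\in C(P,\Lambda)$ is constant on each cell.  Approximating $g$ by characters, and applying
(\ref{eq:near}) to each $S_{a,b}$, gives
\[ \tilde S(g)=\sum_{a,b}g(B_a)g(C_b)S_{a,b}(1). \]
Pick $s_a\in B_a$ and $t_b\in C_b$, and let $\mu=\sum S_{a,b}(1)\delta_{s_a+t_b}$, a measure
on $R$.  Then $\mu(\chi)=\tilde S(g_\chi)$, where $g_\chi$ is constant on each cell and agrees
with $\chi$ at the chosen points.  So $|\mu(\chi)|\leq\|S\|$, and
$\mu(\chi)\rightarrow S(\chi)$ along a sequence of partitions with mesh tending to zero.
By dominated convergence, $\mu(f)\rightarrow S(f)$ for $f\in A(L)$.  Hence $S$ annihilates
$I(R)$.
\end{proof}

Let $K$ be a compact metrisable abelian group, written multiplicatively.  Choose continuous
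surjections $\theta_i:P_i\rightarrow K$, with Borel right inverses $\kappa_i$.  For
$f\in A(K)$ and $v\in V$, define
\[ Mf(s,t)=f\big(\theta_1(s)\theta_2(t)\big), \qquad
\Pi v(x)=\int_Kv\big(\kappa_1(xy^{-1}),\kappa_2(y)\big)\ dy. \]
Then $M$ takes characters to elementary tensors of norm one, while $\Pi$ takes elementary
tensors to convolutions of bounded functions.  So $M:A(K)\rightarrow V$ and
$\Pi:V\rightarrow A(K)$ are contractions, and clearly
\begin{equation}\label{eq:module}
\Pi M=\id, \qquad \Pi(Mf\cdot v)=f\cdot\Pi v \qquad (f\in A(K),\ v\in V).
\end{equation}
For a closed set $E\subseteq K$, let $E^\sharp=\{(s,t):\theta_1(s)\theta_2(t)\in E\}$, which we
also regard as a subset of $R$.  From the formulae, $M$ maps $I(E)$ and $J(E)$ into the
ideals $I(E^\sharp)$ and $J(E^\sharp)$ of $V$ respectively, and $\Pi$ maps these back into
$I(E)$ and $J(E)$.

\begin{lemma}\label{lem:transfer}
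Let $K=\D$, and choose $\theta_1$ and $\theta_2$ to be homeomorphisms.  A closed set
$E\subseteq\D$ is of synthesis if and only if $E^\sharp$ is of synthesis for $A(L)$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:standard} and~\ref{lem:R}, we may replace $A(L)$ by $V$, which we identify
with $C(\D)\proten C(\D)$.  If $E^\sharp$ is of synthesis and $f\in I(E)$, then
$Mf\in J(E^\sharp)$, so $f=\Pi Mf\in J(E)$.

Conversely, let $E$ be of synthesis, and let $v\in I(E^\sharp)$.  The group $\D$ acts
continuously and isometrically on $V$ by $(y\cdot v)(s,t)=v(sy,ty^{-1})$.  So $v$ lies in the
closed linear span of its components
\[ v_\gamma=\int_\D\overline{\gamma(y)}\,(y\cdot v)\ dy
=(\gamma\otimes1)\cdot M\Pi\big((\overline\gamma\otimes1)v\big) \qquad (\gamma\in\hat\D). \]
As $\Pi((\overline\gamma\otimes1)v)\in I(E)=J(E)$, each $v_\gamma$ lies in $J(E^\sharp)$,
and hence so does $v$.
\end{proof}

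\subsection{Unions and products in general groups}

\begin{theorem}\label{thm:main}
Let $G$ be a non-discrete locally compact group.  There are compact sets
$E_1,E_2\subseteq G$, both of synthesis for $A(G)$, such that $E_1\cup E_2$ is not of
synthesis.  Neither $E_1$ nor $E_2$ is a Ditkin set.
\end{theorem}
\begin{proof}
As $\D\times\D\cong\D$, and the map $E\mapsto E^\sharp$ preserves unions, the first claim
for abelian $G$ follows from Theorem~\ref{thm:cantor} and Lemma~\ref{lem:transfer}.

For general $G$ we use the same reduction as in \cite{KL}.  By the structure theory of
locally compact groups, $G$ contains either a closed copy of $\mathbb R$ or an infinite
compact subgroup.  Every infinite compact group has an infinite abelian subgroup, by
Zelmanov's theorem, \cite{zelmanov}.  So $G$ has a closed non-discrete abelian subgroup $L$.
Closed subgroups are of synthesis, \cite{TT}, and $A(G)/I(L)$ is the Fourier algebra of $L$,
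\cite{herz_sub}.  By Lemma~\ref{lem:standard}(2), the sets which we have found in $L$ also
work in $G$.

The final claim follows from Lemma~\ref{lem:standard}(1).
\end{proof}

Theorem~\ref{thm:universal} also transfers.  Combined with Tomiyama's argument from
\cite{tomiyama}, it gives the following.

\begin{theorem}\label{thm:product}
Let $L$ be a non-discrete locally compact abelian group.  Every separable Banach space is
isomorphic to a complemented subspace of $A(E)$, for some compact set of synthesis
$E\subseteq L$.  Furthermore, there are compact sets of synthesis $E_1,E_2\subseteq L$ such
that $E_1\times E_2$ is not of synthesis in $L\times L$.
\end{theorem}
\begin{proof}
For $E\subseteq\D$, the maps $M$ and $\Pi$ exhibit $A(E)$ as a complemented subspace of
$A(E^\sharp)$.  So the first claim follows from Theorem~\ref{thm:universal} and
Lemma~\ref{lem:transfer}.

Take a separable space $X$ with sequences as in (\ref{eq:ap}).  Let $Z_1\subseteq X^*$ be
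the closed linear span of the $\phi_i$, and let $Z_2=X$.  For $r=1,2$, choose a compact set of
synthesis $E_r$, and bounded maps $j_r:Z_r\rightarrow A(E_r)$ and
$q_r:A(E_r)\rightarrow Z_r$ with $q_rj_r=\id$.  Lift $j_1(\phi_i)$ and $j_2(y_i)$ to
$a_i,b_i\in A(L)$, at most doubling the norms, and set
$f=\sum_ia_i\otimes b_i\in A(L)\proten A(L)=A(L\times L)$.  For $t\in E_2$, applying the
functional $y\mapsto j_2(y)(t)$ to (\ref{eq:ap}) shows that $\sum_ib_i(t)\phi_i=0$.
Applying $j_1$, we see that $f$ vanishes on $E_1\times E_2$.

The bounded functional $a\otimes b\mapsto\ip{q_1(a|_{E_1})}{q_2(b|_{E_2})}$ takes the value
$1$ at $f$.  It annihilates the closure of $I(E_1)\otimes A(L)+A(L)\otimes I(E_2)$, which is
a closed ideal with hull $E_1\times E_2$.  So $f\notin J(E_1\times E_2)$.
\end{proof}

\section{Ditkin's condition at infinity}\label{sec:infinity}

The empty set is always of synthesis, and Eymard's question asks if it is always a Ditkin
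set.  The relevant multipliers are now those of $A(G)$ itself, as in \cite{daws}.  Recall from
\cite{DcH} that the multiplier algebra $MA(G)$ is the dual of $Q$, the closure of $L^1(G)$ in
$MA(G)^*$.  In the same way, the algebra $M_{cb}A(G)$ of completely bounded multipliers
is the dual of a space $Q_{cb}$.  We shall prove a version of Proposition~\ref{prop:coeff}
for members of $Q$.  In place of Theorem~\ref{thm:universal}, we use an infinite product of
copies of Schwartz's example.

\begin{lemma}\label{lem:schwartz}
Let $L$ be a non-discrete locally compact abelian group.  There are a bounded sequence
$(a_n)$ in $A(L)$, a functional $\sigma\in A(L)^*$, and a bounded linear map
$\Theta:A(L)\rightarrow\ell^1$, such that
\[ \Theta(a_n)=e_n, \qquad \Theta(a_nb)=\sigma(b)e_n \qquad (n\in\mathbb N,\ b\in A(L)). \]
\end{lemma}
\begin{proof}
For $r$ near $1$, let $\nu_r$ be normalised surface measure on the sphere of radius $r$ in
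$\mathbb T^3=\mathbb R^3/2\pi\mathbb Z^3$.  Let $\nu=\nu_1$, and let the distribution $\nu'$
be the derivative of $\nu_r$ at $r=1$.  Then $\nu(1)=1$ and $\nu'(1)=0$.  For the character
$\gamma$ given by a non-zero $\xi\in\mathbb Z^3$, we have
\[ |\nu(\gamma)|=\frac{|\sin|\xi||}{|\xi|}\leq\sin1<1, \qquad
|\nu'(\gamma)|=\Big|\cos|\xi|-\frac{\sin|\xi|}{|\xi|}\Big|\leq2. \]
So $\nu'\in A(\mathbb T^3)^*$.  Let $x$ be a smooth function with $x(v)=|v|-1$ near the unit
sphere.  Then $\nu_r(xb)=(r-1)\nu_r(b)$, so $\nu(xb)=0$ and $\nu'(xb)=\nu(b)$, first for
smooth $b$, and then for all $b\in A(\mathbb T^3)$.

Let $K=(\mathbb T^3)^{\mathbb N}$, let $\mu=\nu^{\otimes\mathbb N}$, and let $x_n\in A(K)$ be
the function $x$ in the $n$th variable.  On trigonometric polynomials, let $\tau_n$ be the
product functional with $\nu'$ in the $n$th place and $\nu$ in all others.  If a character
$\gamma$ has $l$ non-trivial factors, then $\sum_n|\tau_n(\gamma)|\leq2l(\sin1)^{l-1}$, which
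is bounded in $l$.  Hence $\Theta_0(b)=(\tau_n(b))_n$ defines a bounded map
$A(K)\rightarrow\ell^1$.  Checking on characters, we see that $\Theta_0(x_nb)=\mu(b)e_n$ for
$b\in A(K)$.

Now form $M$ and $\Pi$ for this group $K$.  Choose a bounded sequence $(a_n)$ in $A(L)$ with
$a_n|_R=Mx_n$, and set $\Theta(b)=\Theta_0\Pi(b|_R)$ and $\sigma(b)=\mu(\Pi(b|_R))$.  The
result follows from (\ref{eq:module}).
\end{proof}

\begin{proposition}\label{prop:Q}
Let $G$ be a locally compact group, let $L$ and $\sigma$ be as above, and let $\omega\in Q$.
There are $u\in A(G\times L)$ and $\Psi\in A(G\times L)^*$ with
\[ \ip{\Psi}{(m\otimes1)u}=\ip{m}{\omega}, \quad
\ip{\Psi}{(m\otimes b)u}=\sigma(b)\ip{m}{\omega} \qquad (m\in MA(G),\ b\in A(L)). \]
\end{proposition}
\begin{proof}
Let $\lambda$ be the left-regular representation, and $C^*_\lambda(G)$ the reduced group
C$^*$-algebra.  For $a\in A(G)$ and $g\in L^1(G)$, the point-wise product $ag\in L^1(G)$
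satisfies $\ip{m}{ag}=\ip{\lambda(g)}{ma}$.  So $a\otimes\lambda(g)\mapsto ag$ extends to a
contraction $A(G)\proten C^*_\lambda(G)\rightarrow Q$; this is the $p=1$ case of the
coefficient maps in \cite{daws}.  By Kaplansky density its adjoint is an isometry, and so it is
onto.  Hence there are $u_n\in A(G)$ and $T_n\in C^*_\lambda(G)$, with
$\sum_n\|u_n\|<\infty$ and $\|T_n\|\leq1$, such that
\[ \ip{m}{\omega}=\sum_n\ip{T_n}{mu_n} \qquad (m\in MA(G)). \]
As $L$ is abelian, $A(G\times L)=L^1(\hat L,A(G))=A(G)\proten A(L)$.  We may thus define
\[ u=\sum_nu_n\otimes a_n, \qquad \ip{\Psi}{a\otimes b}=\sum_n\Theta(b)_n\ip{T_n}{a}
\qquad (a\in A(G),\ b\in A(L)). \]
Both identities now follow from Lemma~\ref{lem:schwartz}.
\end{proof}

\begin{theorem}\label{thm:eymard}
Let $H$ be a locally compact group which has a closed subgroup isomorphic to
$SL_3(\mathbb R)\times L$, with $L$ abelian and non-discrete.  Then there is $u\in A(H)$
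which is not in the closure of $uA(H)$.  This applies to $H=SL_n(\mathbb R)$ for $n\geq4$.
\end{theorem}
\begin{proof}
Let $G=SL_3(\mathbb R)$.  Lafforgue and de la Salle proved in \cite{LdlS} that $1$ is not in
the weak$^*$-closure of $A(G)$ in $M_{cb}A(G)$.  So there is $\omega_0\in Q_{cb}$ which
annihilates $A(G)$ and has $\ip{1}{\omega_0}=1$.

Let $m\mapsto m^\natural$ denote averaging on both sides over $SO(3)$.  This is contractive on
$MA(G)$, fixes $1$, and maps $A(G)$ to itself.  As $G$ is the product of $SO(3)$ and a closed
amenable subgroup, \cite[Proposition~1.6]{CH} shows that a bi-invariant multiplier is
completely bounded, with the same norm.  Since $\int mg^\natural=\int m^\natural g$ for
$g\in L^1(G)$, the map $g\mapsto g^\natural$ extends to a contraction $Q_{cb}\rightarrow Q$.
The image $\omega$ of $\omega_0$ satisfies $\ip{m}{\omega}=\ip{m^\natural}{\omega_0}$, so it
annihilates $A(G)$, and $\ip{1}{\omega}=1$.

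Apply Proposition~\ref{prop:Q} to $\omega$.  Then $\Psi$ annihilates $uA(G\times L)$, while
$\ip{\Psi}{u}=1$.  Restriction $A(H)\rightarrow A(G\times L)$ is a continuous surjective
homomorphism, \cite{herz_sub}, so any extension of $u$ to a member of $A(H)$ has the required
property.  Finally, $(g,t)\mapsto\operatorname{diag}(e^tg,e^{-3t})$ embeds $G\times\mathbb R$
as a closed subgroup of $SL_4(\mathbb R)$.
\end{proof}

All of our constructions need a non-discrete abelian subgroup in which to place the direct
sum.  For a discrete group $G$, every subset is of synthesis if and only if the empty set is
a Ditkin set, see \cite{KL}.  We do not know whether this can fail, for example when
$G=SL_3(\mathbb Z)$.

\end{document}
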